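\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ulim}{\lim\nolimits_{\omega}}

\title{Inequalities between lengths of loops that characterize\\ actions on hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An isometric action of a group assigns a translation length to every conjugacy class. For actions on real trees, the functions that arise in this way were described by Parry, who answered a question of Culler and Morgan. For actions on Gromov hyperbolic spaces much is known about what the length function determines, but there has been no description of the functions that occur. In this article we give one, for all groups. A homogeneous function on unoriented conjugacy classes comes from an action on a hyperbolic space if and only if it satisfies two inequalities in two group elements. The additive error in these inequalities agrees with the best hyperbolicity constant up to a factor of $8$. A third inequality singles out the strongly hyperbolic spaces. We deduce intrinsic descriptions of the marked length spectra of a hyperbolic group, and of the periods of reversible H\"older time changes of a negatively curved geodesic flow.
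\end{abstract}

\tableofcontents

\section{Introduction}

Suppose a group $G$ acts by isometries on a metric space $(X,d)$. The \emph{length function} of the action is
\begin{equation*}
\tau(g):=\lim_{n\to\infty}\frac{d(x,g^nx)}{n};
\end{equation*}
it does not depend on $x\in X$. If $G$ is the fundamental group of a closed negatively curved manifold, acting on the universal cover, then $\tau$ is the marked length spectrum: it assigns to a free homotopy class of loops the length of its closed geodesic. With this example in mind, we call $\ell\colon G\to[0,\infty)$ a \emph{loop function} if
\begin{equation*}
\ell(1)=0\quad\text{and}\quad \ell(g^{-1})=\ell(g)=\ell(hgh^{-1})\quad\text{for all }g,h\in G,
\end{equation*}
and \emph{homogeneous} if moreover $\ell(g^n)=|n|\,\ell(g)$ for all $n\in\Z$. Every length function is a homogeneous loop function.

There are two basic questions about length functions: what do they determine, and which functions occur? For $\R$-trees, Culler and Morgan \cite{CM} treated the first question. They also found necessary conditions for the second, and asked whether these are sufficient. Parry showed that they are.

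\begin{theorem}[\cite{Parry}]\label{th:parry}
A loop function $\ell$ is the length function of an action on an $\R$-tree if and only if the following hold for all $g,h\in G$.
\begin{enumerate}
\item[(i)] Either $\ell(gh)=\ell(gh^{-1})$, or $\max\{\ell(gh),\ell(gh^{-1})\}\le\ell(g)+\ell(h)$.
\item[(ii)] If $\ell(g),\ell(h)>0$, then either $\ell(gh)=\ell(gh^{-1})>\ell(g)+\ell(h)$, or $\max\{\ell(gh),\ell(gh^{-1})\}=\ell(g)+\ell(h)$.
\end{enumerate}
\end{theorem}

For Gromov hyperbolic spaces, the first question has been studied extensively. If $\Gamma$ is a non-elementary hyperbolic group, let $\mathcal D(\Gamma)$ be the set of left-invariant hyperbolic metrics on $\Gamma$ that are quasi-isometric to a word metric. The basic result goes back to Furman.

\begin{theorem}[{\cite{Furman}, see also \cite{OR23}}]\label{th:furman}
Two metrics in $\mathcal D(\Gamma)$ have the same length function if and only if their difference is bounded.
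\end{theorem}

Rigidity theorems of this kind for general groups can be found in \cite{ABO,OOR}. On the second question, the results we are aware of beyond trees concern special geometries. For surface groups, Luo \cite{Luo} characterized the length functions of hyperbolic metrics. Recently, Mart\'inez-Granado and Thurston \cite{MT} characterized the intersection numbers with geodesic currents, by conditions that refer to the way curves cross on the surface. For general hyperbolic spaces, the question of Culler and Morgan has to our knowledge remained open, even for free groups.

The difficulty is that a loop function has forgotten the base point. The \emph{based} lengths $d(x,gx)$ are easy to axiomatize, for trees \cite{Chiswell} as well as for hyperbolic spaces \cite{GKMS}, because they are the metric on an orbit. A loop function, by contrast, is a list of unrelated numbers, one for each class of free loops. To get a space back, one needs a law that relates different classes.

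In this article we show that it suffices to control what happens when two loops $g$ and $h$ are merged at a common point. The four ends can be connected in three ways, with total lengths $\ell(g)+\ell(h)$, $\ell(gh)$ and $\ell(gh^{-1})$. The law is that the largest of these numbers is attained twice, up to an error $C\geq 0$. Precisely, we consider the conditions
\begin{align}
\ell(gh)&\le\max\{\ell(gh^{-1}),\,\ell(g)+\ell(h)\}+C &&\text{for all }g,h,\tag{A}\\
\ell(g)+\ell(h)&\le\max\{\ell(gh),\,\ell(gh^{-1})\}+C &&\text{whenever }\ell(g),\ell(h)>C.\tag{B}
\end{align}
A loop function satisfying (A) and (B) is called a \emph{$C$-pseudo-length}. Our main result is the following.

\begin{theorem}\label{th:main}
Let $G$ be any group.
\begin{enumerate}
\item[(i)] The length function of an action of $G$ on a $\delta$-hyperbolic space is an $8\delta$-pseudo-length.
\item[(ii)] For every $C$-pseudo-length $\ell$ there is an action of $G$ on a complete geodesic $C$-hyperbolic space whose length function satisfies $|\tau-\ell|\le 2C$. If $\ell$ is homogeneous, then $\tau=\ell$.
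\end{enumerate}
In particular, the length functions of actions on Gromov hyperbolic spaces are precisely the homogeneous pseudo-lengths.
\end{theorem}

The case $C=\delta=0$ is Theorem \ref{th:parry}, of which we obtain a new proof. Part (ii) also says that the axioms of Culler and Morgan are stable: an approximate solution is uniformly close to an exact length function, provided that one allows hyperbolic spaces in place of trees.

Our method detects finer geometry, too. Nica and \v Spakula \cite{NS} introduced \emph{strongly hyperbolic} spaces, a class that contains all $\mathrm{CAT}(-1)$ spaces. For a loop function $\ell$, put $t(g):=e^{\ell(g)/2}$ and consider the following condition.
\begin{itemize}
\item[(P)] For every $\eta>0$ there is an $R$ such that, whenever $\ell(g),\ell(h)>R$, each of the three numbers $t(g)t(h)$, $t(gh)$, $t(gh^{-1})$ is at most $1+\eta$ times the sum of the other two.
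\end{itemize}

\begin{theorem}\label{th:strong}
A homogeneous loop function is the length function of an action on a strongly hyperbolic space if and only if it satisfies \textup{(P)}, and \textup{(A)} for some $C$.
\end{theorem}

Since all conditions involve only two elements, we get a local-to-global principle.

\begin{corollary}\label{co:two}
Let $\ell\colon G\to[0,\infty)$ be a function whose restriction to every subgroup generated by two elements is the length function of an action on a $\delta$-hyperbolic (respectively, strongly hyperbolic) space. Then $\ell$ is the length function of an action of $G$ on an $8\delta$-hyperbolic (respectively, strongly hyperbolic) space.
\end{corollary}

We also obtain the existence statement that complements Theorem \ref{th:furman}. Let $\ell_S$ denote the length function of a word metric.

\begin{corollary}\label{co:hypgroup}
Let $\Gamma$ be a non-elementary hyperbolic group. A function $\ell$ is the length function of a metric in $\mathcal D(\Gamma)$ if and only if it is a homogeneous pseudo-length with $\ell\ge c\,\ell_S$ for some $c>0$.
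\end{corollary}

The last application is dynamical. Let $M$ be a closed Riemannian manifold of negative sectional curvature, with marked length spectrum $\ell_M$. The \emph{period function} of $F\colon T^1M\to\R$ assigns to $\gamma\in\pi_1(M)\setminus\{1\}$ the integral of $F$ over the closed geodesic of $\gamma$, and $0$ to $\gamma=1$. We call $F$ \emph{reversible} if $F(-v)=F(v)$. By Liv\v sic's theorem \cite{Livsic}, a H\"older function is determined by its periods up to a coboundary. We determine which periods occur for reversible time changes.

\begin{theorem}\label{th:periods}
A function $\ell$ on $\pi_1(M)$ is the period function of a positive reversible H\"older function on $T^1M$ if and only if it is a homogeneous loop function such that \textup{(A)} holds for some $C$, $\varepsilon\ell$ satisfies \textup{(P)} for some $\varepsilon>0$, and $\ell\ge c\,\ell_M$ for some $c>0$.
\end{theorem}

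The article has the following structure. Section \ref{sec:traces} is a digression on $2\times2$ matrices, where the whole argument can be seen without error terms; nothing in it is needed for the proofs. Section \ref{sec:pseudo} fixes the definitions and gives examples. The two following sections contain the machinery. In Section \ref{sec:necessity} we derive (A), (B) and (P) from an action. In Section \ref{sec:sufficiency} we go back, and construct a metric on $G$ from a pseudo-length. The tool for this is a \emph{rank one sequence} of group elements, along which lengths of products factorize. Section \ref{sec:proofs} contains the proofs of the results stated above.

Some questions are not addressed here. We do not claim that the factor $8$ is optimal. We do not characterize the length functions of $\mathrm{CAT}(-1)$ spaces, or the periods of non-reversible functions. Finally, Parry's work covers lengths in any ordered abelian group, whereas our lengths are real.

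\section{Traces of Matrices and Actions on Trees}\label{sec:traces}

Let $K$ be a complete valued field and $G\subset \mathrm{SL}_2(K)$. If $K$ is non-archimedean, then $G$ acts on a tree, with $\tau(g)=2\max\{\log|\tr g|,0\}$. If $K=\mathbb C$, then $G$ acts on hyperbolic $3$-space, and the same formula holds up to a bounded error. Conditions (A), (B) and (P) are what remains of the identity
\begin{equation}\label{eq:trace}
\tr(g)\tr(h)=\tr(gh)+\tr(gh^{-1})
\end{equation}
after taking absolute values.

Here is a way to recover the geometry from the traces. For a vector $v\in K^2$, let $N$ be the nilpotent matrix $w\mapsto\det(v,w)\,v$. Then
\begin{equation*}
\tr(Np^{-1}q)=\det(pv,qv).
\end{equation*}
These determinants satisfy the three-term Pl\"ucker relation. Hence, their logarithms satisfy the four-point condition that defines hyperbolicity.

The matrix $N$ does not belong to $G$, but it is a limit of rescaled elements of $G$. If $a=\mathrm{diag}(\mu,\mu^{-1})$ lies in $G$ and $|\mu|>1$, then $\mu^{-2n}a^nka^{-n}$ converges to $k_{12}N$ for $v=e_1$. In the limit, identity \eqref{eq:trace} for $g=pNq^{-1}$ and $h=rNs^{-1}$ \emph{is} the Pl\"ucker relation. If $k_{12}=0$ for all $k\in G$, one uses the projection $\lim\mu^{-n}a^n$ instead of $N$.

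We will see that this argument needs neither matrices nor addition. Two related ideas are classical. Otal \cite{Otal} computed the cross ratio of a given negatively curved space as a limit of translation lengths, and Bowditch \cite{Bowditch} built hyperbolic spaces from given cross ratios. In our situation neither a space nor a boundary is given.

\section{Pseudo-Lengths and Hyperbolic Kernels}\label{sec:pseudo}

All actions on metric spaces are by isometries. By a \emph{kernel} on a set $Y$ we mean a symmetric function $\kappa\colon Y\times Y\to[-\infty,\infty)$. We set $e^{-\infty}=0$.

\begin{definition}
A kernel $\kappa$ is \emph{$\delta$-hyperbolic} if for all $x,y,z,w\in Y$
\begin{equation}\label{eq:H}
\kappa(x,y)+\kappa(z,w)\le\max\{\kappa(x,z)+\kappa(y,w),\ \kappa(x,w)+\kappa(y,z)\}+2\delta .
\end{equation}
It is \emph{strongly hyperbolic} if $\rho:=e^{\kappa/2}$ satisfies
\begin{equation}\label{eq:S}
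\rho(x,y)\rho(z,w)\le\rho(x,z)\rho(y,w)+\rho(x,w)\rho(y,z).
\end{equation}
A metric space has one of these properties if its metric has it.
\end{definition}

For metrics, \eqref{eq:H} is Gromov's definition, and \eqref{eq:S} is strong hyperbolicity with parameter $1$ in the sense of \cite[Definition 4.1]{NS}. In terms of the Gromov product $(x|y)_o:=\frac12(d(o,x)+d(o,y)-d(x,y))$, condition \eqref{eq:S} reads
\begin{equation}\label{eq:Sproduct}
e^{-(x|y)_o}\le e^{-(x|z)_o}+e^{-(z|y)_o}.
\end{equation}
A strongly hyperbolic kernel is $(\log2)$-hyperbolic. Every $\mathrm{CAT}(-1)$ space is strongly hyperbolic \cite[Theorem 5.1]{NS}.

\begin{lemma}\label{lem:kernel}
Let $G$ act on a set $Y$, and let $\kappa$ be an invariant kernel such that $\kappa(x,x)$ is a finite constant. If $\kappa$ is $\delta$-hyperbolic (respectively, strongly hyperbolic), then there is an invariant metric $d$ on $Y$ with the same property such that $d-\kappa$ is bounded.
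\end{lemma}

\begin{proof}
In the strongly hyperbolic case let $\delta:=\log 2$. Both conditions are unchanged if a constant is added to $\kappa$, so we may assume $\kappa(x,x)=0$. For $z=w$, condition \eqref{eq:H} says $\kappa(x,y)\le\kappa(x,z)+\kappa(y,z)+2\delta$. Taking $x=y$ gives $\kappa\ge-\delta$. Thus, $d(x,y):=\kappa(x,y)+2\delta+1$ for $x\ne y$ and $d(x,x):=0$ defines a metric. For four distinct points, $d$ inherits \eqref{eq:H} or \eqref{eq:S} from $\kappa$. If two of the points coincide, then the triangle inequality gives \eqref{eq:H} with $\delta=0$, and this implies \eqref{eq:S}.
\end{proof}

To pass to geodesic spaces we use the injective hull.

\begin{proposition}[{\cite[Propositions 1.3 and 3.7]{Lang}}]\label{prop:hull}
Every $\delta$-hyperbolic metric space $X$ embeds isometrically into a complete geodesic $\delta$-hyperbolic space $\mathrm E(X)$, and every action on $X$ extends to an action on $\mathrm E(X)$.
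\end{proposition}

The extended action has the same length function, since $\tau$ does not depend on the base point.

\begin{example}
The $0$-pseudo-lengths are the loop functions that satisfy conditions (i) and (ii) of Theorem \ref{th:parry}. Indeed, (i) is (A) for the two pairs $(g,h)$ and $(g,h^{-1})$, and in the presence of (i), condition (ii) is equivalent to (B).
\end{example}

\begin{example}
If $\varphi\colon G\to\R$ is a homogeneous quasimorphism of defect $C$, then $|\varphi|$ is a $C$-pseudo-length. The Euclidean norm on $\Z^2$ satisfies (A) but not (B), for any $C$. This norm also shows that two generators cannot be replaced by one in Corollary \ref{co:two}.
\end{example}

\begin{example}
The restriction on $g$ and $h$ in (B) cannot be dropped. If $g$ is a translation of the real line and $h$ is a reflection, then $\tau(gh)=\tau(gh^{-1})=0$.
\end{example}

\section{From Actions to Pseudo-Lengths}\label{sec:necessity}

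In this section $G$ acts on a $\delta$-hyperbolic space $X$, which need not be geodesic. We put $D:=4\delta$, fix $o\in X$, and write $|g|:=d(o,go)$.

\subsection{An Isometry and its Inverse}

\begin{lemma}\label{lem:inverse}
For all $x,y\in X$ and $h\in G$,
\begin{align}
d(x,hy)&\le\max\{d(x,h^{-1}y),\ d(x,y)+\tau(h)\}+D,\label{eq:d1}\\
d(x,y)+\tau(h)&\le\max\{d(x,hy),\ d(x,h^{-1}y)\}+D\qquad\text{if }\tau(h)>\delta.\label{eq:d2}
\end{align}
\end{lemma}

\begin{proof}
Let $\sigma:=d(y,h^2y)-d(y,hy)$. Apply \eqref{eq:H} to the points $x,y,hy,h^{-1}y$ and subtract $d(y,hy)$. This shows that each of the three numbers
\begin{equation*}
d(x,hy),\qquad d(x,h^{-1}y),\qquad d(x,y)+\sigma
\end{equation*}
is at most the maximum of the other two plus $2\delta$. So it suffices to prove
\begin{equation}\label{eq:sigma}
\sigma-2\delta\le\tau(h)\le\max\{\delta,\ \sigma+2\delta\}.
\end{equation}
The first of these inequalities appears in \cite{OR18}; we include the short argument. For $x=h^{-n}y$ and $n\geq 1$, the three numbers are $a_{n+1}$, $a_{n-1}$ and $a_n+\sigma$, where $a_n:=d(y,h^ny)$. Suppose $\sigma>2\delta$. Then $a_{n-1}\le a_n$ forces $a_{n+1}\ge a_n+\sigma-2\delta$. By induction this holds for all $n\ge1$, so $\tau(h)\ge\sigma-2\delta$. For $\sigma\le2\delta$ that inequality is trivial. On the other hand, $a_{n+1}\le\max\{a_{n-1}+2s,\ a_n+s\}$ for $s:=\max\{\delta,\sigma+2\delta\}$. Hence $a_n\le a_1+ns$, and $\tau(h)\le s$.
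\end{proof}

\subsection{Diagonal Coefficients}\label{sec:diagonal}

Let $k\in G$ satisfy $\lambda:=\tau(k)\ge D/2$. The numbers $b_n:=|k^n|-n\lambda$ are non-negative by subadditivity. Inequality \eqref{eq:d1} for $x=k^{-1}o$, $y=o$ and $h=k^n$ gives
\begin{equation*}
b_{n+1}\le\max\{b_{n-1}-2\lambda+D,\ |k|-\lambda+D\}\qquad(n\geq 1),
\end{equation*}
so that $b_n\le|k|+D$ for all $n\ge0$. We can therefore define $F=F_k\colon G\to[-\infty,\infty)$ by
\begin{equation*}
F(u):=\limsup_{m,n\to\infty}\big(|k^muk^n|-(m+n)\lambda\big)-\limsup_{n\to\infty}b_n .
\end{equation*}
In the picture of Section \ref{sec:traces}, this function measures a diagonal entry of $u$ in an eigenbasis of $k$. By definition,
\begin{equation}\label{eq:F0}
F(1)=0\quad\text{and}\quad F(k^{\pm1}u)=F(uk^{\pm1})=F(u)\pm\lambda .
\end{equation}
Lemma \ref{lem:inverse} for $x=(k^mu)^{-1}o$ and $y=k^no$ gives, in the limit,
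\begin{equation}\label{eq:F1}
F(uh)\le\max\{F(uh^{-1}),\ F(u)+\tau(h)\}+D,
\end{equation}
and for $u=1$
\begin{align}
F(h)&\le\max\{F(h^{-1}),\ \tau(h)\}+D,\label{eq:F2}\\
\tau(h)&\le\max\{F(h),\ F(h^{-1})\}+D\qquad\text{if }\tau(h)>\delta.\label{eq:F3}
\end{align}

\begin{proposition}\label{prop:necessity}
The length function $\tau$ satisfies \textup{(A)} and \textup{(B)} with $C=2D=8\delta$.
\end{proposition}

\begin{proof}
We start with (B). Suppose $\tau(g),\tau(h)>2D$, and take $k=g$. Replacing $h$ by $h^{-1}$ if necessary, we have $F(h)\ge F(h^{-1})$. Then $F(h)\ge\tau(h)-D$ by \eqref{eq:F3}. By \eqref{eq:F0}, the number $F(gh)=F(h)+\lambda$ is finite, and
\begin{equation*}
F((gh)^{-1})=F(h^{-1})-\lambda\le F(gh)-2\lambda<F(gh)-D .
\end{equation*}
So \eqref{eq:F2} for $gh$ gives $\tau(gh)\ge F(gh)-D\ge\tau(g)+\tau(h)-2D$.

For (A), we write $a:=\tau(g)$ and $b:=\tau(h)$, and take $k=gh$. We may assume $\lambda>a+b+2D$, and have to show $\tau(gh^{-1})\ge\lambda-2D$. Put $p:=F(h)$ and $q:=F(h^{-1})$. Since $g=kh^{-1}$, we have $F(g)=q+\lambda$ and $F(g^{-1})=p-\lambda$. Thus \eqref{eq:F2} for $g$ and for $h$ reads
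\begin{equation*}
q+\lambda\le\max\{p-\lambda,\ a\}+D\quad\text{and}\quad p\le\max\{q,\ b\}+D .
\end{equation*}
Together, $q\le\max\{q-2\lambda+2D,\ b-2\lambda+2D,\ a-\lambda+D\}$. If $q$ is finite, the first entry is smaller than $q$. The second entry is smaller than the third. Therefore
\begin{equation*}
q\le a-\lambda+D<-b-D\quad\text{and}\quad p\le b+D .
\end{equation*}
Now \eqref{eq:F1} for $u=h^{-1}$ says $0\le\max\{F(h^{-2}),\ q+b\}+D$, whence $F(h^{-2})\ge-D$. For $u=h$ it says $F(h^2)\le\max\{0,\ p+b\}+D\le2b+2D$. As $gh^{-1}=kh^{-2}$, we get
\begin{equation*}
F(gh^{-1})\ge\lambda-D\quad\text{and}\quad F((gh^{-1})^{-1})\le2b+2D-\lambda<\lambda-2D .
\end{equation*}
By \eqref{eq:F2} for $gh^{-1}$, this implies $\tau(gh^{-1})\ge\lambda-2D$.
\end{proof}

\subsection{The Strongly Hyperbolic Case}

\begin{proposition}\label{prop:necessityP}
If $X$ is strongly hyperbolic, then $\tau$ satisfies \textup{(P)}, with an $R$ that depends only on $\eta$.
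\end{proposition}

\begin{proof}
We have $\delta=\log2$. Let $\rho:=e^{d/2}$ and $t:=e^{\tau/2}$. For $y\in X$ and $h\in G$ put $s:=\rho(y,h^2y)/\rho(y,hy)$. By \eqref{eq:S}, each of the numbers
\begin{equation*}
\rho(x,hy),\qquad\rho(x,h^{-1}y),\qquad s\,\rho(x,y)
\end{equation*}
is at most the sum of the other two. In particular, $r_n:=\rho(y,h^ny)$ satisfies $|r_{n+1}-sr_n|\le r_{n-1}$ for $n\ge1$. Induction gives $r_n\le r_1(s+1)^n$, and for $s>2$ also $r_{n+1}\ge(s-1)r_n$. Since $t(h)\ge1$, it follows in all cases that $|s-t(h)|\le1$. Hence,
\begin{equation*}
\rho(x,hy)\le\rho(x,h^{-1}y)+(t(h)+1)\rho(x,y),\qquad
(t(h)-1)\rho(x,y)\le\rho(x,hy)+\rho(x,h^{-1}y).
\end{equation*}

Now let $\tau(g),\tau(h)>R\ge2\log2$, and put $\Phi:=e^{F_g/2}$. We pass to the upper limit in the last two inequalities as in Section \ref{sec:diagonal}, and obtain for all $u\in G$
\begin{equation}\label{eq:Phi}
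\Phi(u)\le\Phi(u^{-1})+t(u)+1\quad\text{and}\quad t(u)-1\le\Phi(u)+\Phi(u^{-1}).
\end{equation}
Let $\mu:=t(g)\ge2$, $P:=\Phi(h)$ and $Q:=\Phi(h^{-1})$. By \eqref{eq:F0}, the inequalities \eqref{eq:Phi} for $u=gh$ and $u=gh^{-1}$ say
\begin{equation}\label{eq:PQ}
|t(gh)-\mu P|\le Q/\mu+1\quad\text{and}\quad|t(gh^{-1})-\mu Q|\le P/\mu+1 .
\end{equation}
For $u=h^{\pm1}$ they say that each of $\mu P$, $\mu Q$, $\mu t(h)$ is at most the sum of the other two plus $\mu$. Consequently, each of $t(gh)$, $t(gh^{-1})$, $t(g)t(h)$ is at most the sum of the other two plus
\begin{equation*}
E:=(P+Q)/\mu+2+\mu .
\end{equation*}
Let $T$ be the largest of these three numbers, so that $T\ge\mu t(h)\ge2$. From \eqref{eq:PQ} we get $\frac34\mu(P+Q)\le2T+2\le3T$. Thus
\begin{equation*}
E\le\frac{4T}{\mu^2}+\frac{2T}{\mu t(h)}+\frac{T}{t(h)}\le7e^{-R/2}\,T .
\end{equation*}
So $(1-7e^{-R/2})T$ is at most the sum of the other two numbers. For the two smaller numbers there is nothing to prove.
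\end{proof}

\section{From Pseudo-Lengths to Actions}\label{sec:sufficiency}

In this section $\ell$ is a $C$-pseudo-length on $G$, not necessarily homogeneous, and $a\in G$ is an element with $\ell(a)>2C$. We write $\lambda_n:=\ell(a^n)$. Invariance of $\ell$ under inversion and under cyclic permutation of a product is used without comment.

\subsection{Growth along Powers}

\begin{lemma}\label{lem:powers}
If $\ell(x)>C$, then $\ell(x^{n+1})\ge\ell(x^n)+\ell(x)-C$ for all $n\ge0$.
\end{lemma}

\begin{proof}
This is clear for $n=0$. Let $n\ge1$ and assume the claim for all smaller exponents. Then $\ell(x^n)>\ell(x^{n-1})$ and $\ell(x^n)\ge\ell(x)>C$. Condition (B) gives
\begin{equation*}
\ell(x^n)+\ell(x)-C\le\max\{\ell(x^{n+1}),\ \ell(x^{n-1})\},
\end{equation*}
and the left side exceeds $\ell(x^{n-1})$.
\end{proof}

In particular, $\lambda_n\to\infty$ and $\lambda_{n+1}\ge\lambda_n+C$. Condition (A) for $g=h=a^n$ gives $\lambda_{2n}\le2\lambda_n+C$.

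\begin{lemma}\label{lem:growth}
For all $u,v\in G$, the sequences $\ell(a^nu)-\lambda_n$ and $\ell(a^nua^{-n}v)-2\lambda_n$, $n\ge0$, are bounded above.
\end{lemma}

\begin{proof}
Put $c_n:=\ell(ua^n)$ for $n\in\Z$, and $K:=c_0+c_1+2C$. For $n\ge1$, condition (A) for the pairs $(ua,a^n)$ and $(u,a^{1-n})$ gives
\begin{equation*}
c_{n+1}\le\max\{c_{1-n},\ c_1+\lambda_n\}+C\quad\text{and}\quad c_{1-n}\le\max\{c_{n-1},\ c_0+\lambda_{n-1}\}+C .
\end{equation*}
Hence $c_{n+1}\le\max\{c_{n-1}+2C,\ \lambda_{n+1}+K\}$. Since $\lambda_{n-1}+2C\le\lambda_{n+1}$, induction shows $c_n\le\lambda_n+K$ for all $n\ge0$. This is the first claim. The second follows from the first, because (A) for the pair $(a^nu,a^{-n}v)$ says
\begin{equation*}
\ell(a^nua^{-n}v)\le\max\{\ell(a^{2n}uv^{-1}),\ \ell(a^nu)+\ell(a^nv^{-1})\}+C .\qedhere
\end{equation*}
\end{proof}

\subsection{Rank One Sequences}

We fix a non-principal ultrafilter $\omega$ on the natural numbers, and take limits along $\omega$ in $[-\infty,\infty]$.

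\begin{definition}\label{def:rankone}
A \emph{rank one sequence} consists of elements $N_n\in G$ and real numbers $\nu_n\to\infty$ with the following two properties.
\begin{enumerate}
\item[(i)] The function $f(x):=\ulim(\ell(N_nx)-\nu_n)$ never takes the value $+\infty$, and is not identically $-\infty$.
\item[(ii)] At least one of the following statements is true:
\begin{enumerate}
\item[(a)] $\ulim(\ell(N_n^2x)-2\nu_n)=-\infty$ for all $x\in G$;
\item[(b)] $\ulim(\ell(N_nxN_n^{-1}y)-2\nu_n)=-\infty$ for all $x,y\in G$.
\end{enumerate}
\end{enumerate}
\end{definition}

Case (a) imitates the nilpotent matrix of Section \ref{sec:traces}, and case (b) imitates the projection.

\begin{proposition}\label{prop:existence}
A rank one sequence exists.
\end{proposition}

\begin{proof}
Suppose first that there are $k,u\in G$ with $\ulim(\ell(a^nka^{-n}u)-2\lambda_n)>-\infty$. We take $N_n:=a^nka^{-n}$ and $\nu_n:=2\lambda_n$. Then $f(u)>-\infty$, and $f<\infty$ by Lemma \ref{lem:growth}. Since $N_n^2=a^nk^2a^{-n}$, the same lemma shows that $\ell(N_n^2x)-\nu_n$ is bounded above. This implies (a).

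If there are no such $k$ and $u$, we take $N_n:=a^n$ and $\nu_n:=\lambda_n$. Then $f(1)=0$, and $f<\infty$ by Lemma \ref{lem:growth}. Statement (b) is the assumption of this case.
\end{proof}

From now on a rank one sequence is fixed, and we drop the index $n$ from $N$ and $\nu$. Note that $\ell(Nx)\to\infty$ along $\omega$ whenever $f(x)$ is finite.

\begin{lemma}\label{lem:factor}
For all $x,y\in G$,
\begin{align}
\ulim\big(\ell(NxNy)-2\nu\big)&\le f(x)+f(y)+C,\label{eq:fac1}\\
\ulim\big(\ell(NxN^{-1}y)-2\nu\big)&\le f(x)+f(y^{-1})+C.\label{eq:fac2}
\end{align}
If $\ell$ satisfies \textup{(P)}, then both inequalities hold without the term $C$.
\end{lemma}

\begin{proof}
For \eqref{eq:fac1} we take $g=Nx$ and $h=Ny$. Then $\ell(gh^{-1})=\ell(xy^{-1})$ does not depend on $n$. Inequality \eqref{eq:fac2} is trivial in case (b). In case (a) we take $g=Nx$ and $h=N^{-1}y$, so that $\ell(h)=\ell(Ny^{-1})$ and $\ell(gh^{-1})=\ell(N^2xy^{-1})$. For both choices of $g$ and $h$ we have
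\begin{equation}\label{eq:small}
\ulim(\ell(gh^{-1})-2\nu)=-\infty ,
\end{equation}
and the claim follows from (A) by subtracting $2\nu$ and passing to the limit.

Now assume (P). If the right side of the inequality in question is $-\infty$, then the term $C$ plays no role. Otherwise, $\ell(g)$ and $\ell(h)$ tend to $\infty$ along $\omega$. So, for each $\eta>0$,
\begin{equation*}
t(gh)\le(1+\eta)\big(t(gh^{-1})+t(g)t(h)\big)
\end{equation*}
holds for $\omega$-almost all $n$. We divide by $e^{\nu}$, pass to the limit using \eqref{eq:small}, and let $\eta\to0$.
\end{proof}

\subsection{The Four-Point Condition}

The function $f$ defines a left-invariant kernel on $G$:
\begin{equation*}
\beta(p,q):=\max\{f(p^{-1}q),\ f(q^{-1}p)\}.
\end{equation*}
The following proposition is the main step. It turns the relation between two \emph{loops} into a relation between four \emph{points}.

\begin{proposition}\label{prop:fourpoint}
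The kernel $\beta$ is $C$-hyperbolic. If $\ell$ satisfies \textup{(P)}, then $\beta$ is strongly hyperbolic.
\end{proposition}

\begin{proof}
Let $p,q,r,s\in G$. We have to bound $\beta(p,q)+\beta(r,s)$, and may assume that this sum is finite. Conditions \eqref{eq:H} and \eqref{eq:S} are symmetric under $p\leftrightarrow q$ and under $r\leftrightarrow s$. So we may also assume $\beta(p,q)=f(q^{-1}p)$ and $\beta(r,s)=f(s^{-1}r)$. Consider
\begin{equation*}
g:=pNq^{-1}\quad\text{and}\quad h:=rNs^{-1}.
\end{equation*}
Then $\ulim(\ell(g)-\nu)=\beta(p,q)$ and $\ulim(\ell(h)-\nu)=\beta(r,s)$. In particular, $\ell(g)$ and $\ell(h)$ tend to $\infty$ along $\omega$. Further,
\begin{equation*}
\ell(gh)=\ell\big(N(q^{-1}r)N(s^{-1}p)\big)\quad\text{and}\quad
\ell(gh^{-1})=\ell\big(N(q^{-1}s)N^{-1}(r^{-1}p)\big).
\end{equation*}
By Lemma \ref{lem:factor},
\begin{align*}
\ulim(\ell(gh)-2\nu)&\le\beta(q,r)+\beta(p,s)+C,\\
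\ulim(\ell(gh^{-1})-2\nu)&\le\beta(q,s)+\beta(p,r)+C.
\end{align*}
Condition (B) applies to $(g,h)$ for $\omega$-almost all $n$. Subtracting $2\nu$ and passing to the limit, we obtain \eqref{eq:H} with $\delta=C$.

If (P) holds, then the last two displayed inequalities are true without $C$. For each $\eta>0$ we have $t(g)t(h)\le(1+\eta)(t(gh)+t(gh^{-1}))$ for $\omega$-almost all $n$. Dividing by $e^\nu$, passing to the limit and letting $\eta\to0$ gives \eqref{eq:S}.
\end{proof}

\subsection{The Metric and its Length Function}

The kernel $\beta$ may be $-\infty$ on the diagonal; it behaves like a function on pairs of points at infinity. We get an interior point by specifying two points at infinity. Choose $u\in G$ with $f(u)>-\infty$, let $U:=\{1,u^{-1}\}$, and define
\begin{equation*}
\kappa(x,y):=\max_{v,w\in U}\beta(xv,yw).
\end{equation*}

\begin{proposition}\label{prop:metric}
There is a left-invariant $C$-hyperbolic metric on $G$ whose length function satisfies $|\tau-\ell|\le C$. If $\ell$ satisfies \textup{(P)}, then there is a left-invariant strongly hyperbolic metric with the same estimate.
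\end{proposition}

\begin{proof}
The kernel $\kappa$ is left-invariant, and $\kappa(x,x)=\kappa(1,1)\ge\beta(u^{-1},1)\ge f(u)$ is a finite constant. It inherits \eqref{eq:H} or \eqref{eq:S} from $\beta$: choose elements of $U$ that attain the two maxima on the left side, apply Proposition \ref{prop:fourpoint}, and bound each term on the right side by the corresponding value of $\kappa$. Lemma \ref{lem:kernel} now provides the metric. Its length function is $\tau(x)=\lim_m\kappa(1,x^m)/m$.

We show $\tau(x)\le\ell(x)+C$. The number $\kappa(1,x^m)$ is the maximum of the numbers $f(v^{-1}x^{\pm m}w)$ with $v,w\in U$. Each of these has the form $c_m=f(yz^m)$, where $y=v^{-1}w$ and $z=w^{-1}x^{\pm1}w$. Note that $\ell(z)=\ell(x)$. Condition (A) for the pair $(Nyz^m,z)$ gives, in the limit,
\begin{equation*}
c_{m+1}\le\max\{c_{m-1},\ c_m+\ell(x)\}+C .
\end{equation*}
By induction, $c_m\le\max\{c_0,c_1,0\}+m(\ell(x)+C)$ for $m\ge0$. This proves the upper bound.

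It remains to show $\tau(x)\ge\ell(x)-C$, for which we may assume $\ell(x)>C$. By Lemma \ref{lem:powers} we have $\ell(x^m)>C$ and $\ell(x^m)\ge m(\ell(x)-C)$ for $m\ge1$. Condition (B) for the pair $(Nu,x^m)$ gives, in the limit,
\begin{equation*}
f(u)+\ell(x^m)\le\max\{f(ux^m),\ f(ux^{-m})\}+C .
\end{equation*}
Here $f(ux^{\pm m})\le\beta(u^{-1},x^{\pm m})\le\kappa(1,x^{\pm m})=\kappa(1,x^m)$. Dividing by $m$ and letting $m\to\infty$ finishes the proof.
\end{proof}

\section{Proofs of the Main Results}\label{sec:proofs}

\subsection{Arbitrary Groups}

\begin{proof}[Proof of Theorem \ref{th:main}]
Part (i) is Proposition \ref{prop:necessity}. For (ii), suppose first that $\ell\le2C$ everywhere. Then we equip $G$ with the metric in which distinct points have distance $1$. It is $0$-hyperbolic and has $\tau=0$. Otherwise there is an $a$ with $\ell(a)>2C$, and we use the metric of Proposition \ref{prop:metric}. In both cases $|\tau-\ell|\le2C$, and Proposition \ref{prop:hull} provides the complete geodesic space. If $\ell$ is homogeneous, then $|\tau(g)-\ell(g)|=|\tau(g^n)-\ell(g^n)|/n\le2C/n$ for all $n\geq 1$.
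\end{proof}

\begin{proof}[Proof of Theorem \ref{th:strong}]
The conditions are necessary by Propositions \ref{prop:necessity} and \ref{prop:necessityP}. Conversely, (P) for $\eta=1$ gives
\begin{equation*}
\ell(g)+\ell(h)\le\max\{\ell(gh),\ell(gh^{-1})\}+4\log2
\end{equation*}
whenever $\ell(g),\ell(h)>R$. So $\ell$ is a $C$-pseudo-length for $C$ large enough. We now argue as in the previous proof, using the second statement of Proposition \ref{prop:metric}.
\end{proof}

Note that in both proofs $\ell$ is realized by a left-invariant metric on $G$ itself.

\begin{proof}[Proof of Corollary \ref{co:two}]
Each condition in the definition of a homogeneous loop function, and each instance of (A), (B) and (P), takes place in a subgroup generated by two elements. The constants in Propositions \ref{prop:necessity} and \ref{prop:necessityP} do not depend on that subgroup. So Theorems \ref{th:main} and \ref{th:strong} apply.
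\end{proof}

\subsection{Hyperbolic Groups}

Let $\Gamma$ be a non-elementary hyperbolic group with word length $|\cdot|_S$. We use the following result of Delzant, Guichard, Labourie and Mozes \cite[Section 2.2]{DGLM}: there are a finite set $V\subset\Gamma$ and a constant $K>0$ such that
\begin{equation}\label{eq:DGLM}
|x|_S\le K\max_{v\in V}\ell_S(xv)+K\qquad\text{for all }x\in\Gamma .
\end{equation}

\begin{lemma}\label{lem:qi}
A left-invariant metric $d$ on $\Gamma$ with $\tau\ge c\,\ell_S$ for some $c>0$ is quasi-isometric to the word metric.
\end{lemma}

\begin{proof}
The triangle inequality bounds $d(1,x)$ by a multiple of $|x|_S$. For $v\in V$ we have $d(1,x)+d(1,v)\ge d(1,xv)\ge\tau(xv)\ge c\,\ell_S(xv)$. Now \eqref{eq:DGLM} gives the lower bound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:hypgroup}]
The conditions are necessary by Theorem \ref{th:main}(i) and because $d$ is quasi-isometric to the word metric. Conversely, $\ell$ is the length function of a left-invariant hyperbolic metric on $\Gamma$, and this metric lies in $\mathcal D(\Gamma)$ by Lemma \ref{lem:qi}.
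\end{proof}

\subsection{Periods of H\"older Functions}

Let $\Gamma:=\pi_1(M)$. We rescale $M$ so that its curvature is at most $-1$; this does not change the set of period functions. The universal cover $\widetilde M$ is then $\mathrm{CAT}(-1)$, and $e^{-(\xi|\xi')_o}$ is a metric on $\partial\widetilde M$ for $o\in\widetilde M$.

Theorem \ref{th:periods} follows from Theorem \ref{th:strong} and the next proposition, since $\ell_M$ and $\ell_S$ are comparable. The relation between metrics on $\Gamma$ and time changes is well known; see \cite{CMR} for a recent account. We prove the version that we need. The estimate in the second half of the proof is modelled on \cite[Section 6]{NS}.

\begin{proposition}
A function $\ell$ on $\Gamma$ is the period function of a positive reversible H\"older function if and only if $\ell\ge c\,\ell_M$ for some $c>0$ and, for some $\varepsilon>0$, $\varepsilon\ell$ is the length function of an action on a strongly hyperbolic space.
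\end{proposition}

\begin{proof}
\emph{The conditions are sufficient.} By Theorem \ref{th:strong} and its proof, $\varepsilon\ell$ is the length function of a left-invariant strongly hyperbolic metric $d$ on $\Gamma$. Let $(x|y)$ denote its Gromov product at $1$. By Lemma \ref{lem:qi}, the map $xo\mapsto x$ extends to a quasi-isometric embedding of $\widetilde M$ into the geodesic hyperbolic space $\mathrm E(\Gamma,d)$. Such maps distort Gromov products at most affinely \cite[Chapter 5, Proposition 15]{GH}. So there are $\alpha,K>0$ with $(x|y)\ge\alpha\,(xo|yo)_o-K$. By \eqref{eq:Sproduct},
\begin{equation*}
\big|e^{-(z|x)}-e^{-(z|y)}\big|\le e^{K}e^{-\alpha(xo|yo)_o}\qquad\text{for all }x,y,z\in\Gamma .
\end{equation*}
Since $0\le(z|x)\le d(1,z)$, the limit $(z|\xi)$ of $(z|x)$ as $xo\to\xi\in\partial\widetilde M$ exists, and is $\alpha$-H\"older in $\xi$. Hence
\begin{equation*}
b(\gamma,\xi):=\lim_{xo\to\xi}\big(d(1,\gamma x)-d(1,x)\big)=d(1,\gamma)-2(\gamma^{-1}|\xi)
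\end{equation*}
is $\alpha$-H\"older in $\xi$ and satisfies $b(\gamma\gamma',\xi)=b(\gamma,\gamma'\xi)+b(\gamma',\xi)$. At the attracting fixed point $\gamma^+$ of $\gamma\ne1$ we have $b(\gamma,\gamma^+)=\lim_n\big(d(1,\gamma^{n+1})-d(1,\gamma^n)\big)=\varepsilon\ell(\gamma)$.

By a theorem of Ledrappier \cite{Ledrappier}, for every such H\"older cocycle there is a H\"older function $F_1$ on $T^1M$ whose periods are $b(\gamma,\gamma^+)$. The function $F_2(v):=(F_1(v)+F_1(-v))/2\varepsilon$ is reversible and has periods $\ell$. Measures on closed orbits are dense among the invariant probability measures of the geodesic flow $\phi_s$ \cite{Sigmund}. So $F_2$ has integral at least $c$ for each invariant probability measure. It follows that
\begin{equation*}
F:=\frac1{2T}\int_{-T}^{T}F_2\circ\phi_s\,ds
\end{equation*}
is positive for large $T$; otherwise a limit of measures on orbit segments would give $F_2$ a non-positive integral. The function $F$ is H\"older, reversible, and has periods $\ell$.

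\emph{The conditions are necessary.} Let $\ell$ be the period function of $F$. Clearly $\ell\ge(\min F)\,\ell_M$. Now let $d$ denote the distance in $\widetilde M$, and let $\kappa(x,y)$ be the integral of $F$ along the geodesic $[x,y]$. This is an invariant non-negative kernel that vanishes on the diagonal. For $x$ on the axis of $\gamma$ we have $\kappa(x,\gamma^nx)=n\ell(\gamma)$. By Lemma \ref{lem:kernel}, it suffices to show that $\varepsilon\kappa$ is strongly hyperbolic for some $\varepsilon>0$.

Below, $K$ denotes constants that depend only on $M$ and $F$. By \cite[Lemma 3.2]{PPS} there is an $\alpha\in(0,1]$ with $|\kappa(x,z)-\kappa(y,z)|\le K\,d(x,y)^\alpha$ whenever $d(x,y)\le1$. Subdividing $[x,y]$, we get
\begin{equation}\label{eq:holder}
|\kappa(x,z)-\kappa(y,z)|\le K\max\{d(x,y),\ d(x,y)^\alpha\}\qquad\text{for all }x,y,z .
\end{equation}
For $m,p,q\in\widetilde M$ put $\Delta_m(p,q):=\kappa(p,m)+\kappa(m,q)-\kappa(p,q)$. We claim that
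\begin{equation}\label{eq:Delta}
\Delta_m(p,q)\ge-K\quad\text{and}\quad|\Delta_m(p,q)|\le K\max\{(p|q)_m,\ (p|q)_m^{\alpha/2}\}.
\end{equation}
For the first inequality, choose a point $m''$ within a uniformly bounded distance of all three sides of the triangle $m,p,q$. By \eqref{eq:holder}, $\Delta_m(p,q)$ differs from $2\kappa(m,m'')\ge0$ by a bounded amount. For the second, let $m'$ be the point of $[p,q]$ closest to $m$, and let $h:=d(m,m')$. In a $\mathrm{CAT}(-1)$ space, $\cosh d(m,p)\ge\cosh h\,\cosh d(m',p)$. This implies $d(m,p)\ge d(m',p)+\log\cosh h$, and the same holds for $q$. Thus $(p|q)_m\ge\log\cosh h$, and so $h\le K\max\{(p|q)_m,(p|q)_m^{1/2}\}$. As $\kappa(p,q)=\kappa(p,m')+\kappa(m',q)$, the claim follows from \eqref{eq:holder}.

Consider four points $x,y,z,w$, labelled in such a way that the sums
\begin{equation*}
S_1:=d(x,y)+d(z,w),\qquad S_2:=d(x,w)+d(y,z),\qquad S_3:=d(x,z)+d(y,w)
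\end{equation*}
satisfy $S_1\ge S_2\ge S_3$. Let $R:=(S_2-S_3)/4$, so that $(y|w)_x-(y|z)_x=2R$. Let $m\in[x,y]$ be the point with $d(x,m)=(y|z)_x+R$. For every point $p$ we have $(x|p)_m-(y|p)_m=d(x,m)-(y|p)_x$. Therefore
\begin{equation*}
(x|z)_m=(y|z)_m+R\quad\text{and}\quad(y|w)_m=(x|w)_m+R .
\end{equation*}
Since $(x|y)_m=0$, inequality \eqref{eq:Sproduct} in $\widetilde M$ gives $1\le e^{-(y|z)_m}(1+e^{-R})$. So $(y|z)_m\le e^{-R}$, and likewise $(x|w)_m\le e^{-R}$. The inequality $S_1\ge S_2$ means $(z|w)_m\le(x|w)_m+(y|z)_m$, so $(z|w)_m\le2e^{-R}$. Finally, $(x|z)_m$ and $(y|w)_m$ are at most $R+1$.

Let $T_1,T_2,T_3$ be the three sums formed with $\kappa$ in place of $d$. Each $T_i$ equals $\sum_p\kappa(m,p)$, summed over the four points, minus the values of $\Delta_m$ on the two pairs that occur in $T_i$. By \eqref{eq:Delta}, there is a constant $K$ such that
\begin{equation*}
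|T_1-T_2|\le Ke^{-\alpha R/2}\quad\text{and}\quad-K\le T_i-T_3\le K(1+R)\quad\text{for }i=1,2 .
\end{equation*}
Choose $\theta>0$ with $\theta K\le\min\{\alpha/2,1/4\}$. Then $e^{\theta T_3}\le e^{1/4}\min\{e^{\theta T_1},e^{\theta T_2}\}\le e^{\theta T_1}+e^{\theta T_2}$. For $\{i,j\}=\{1,2\}$ we have
\begin{equation*}
e^{\theta(T_i-T_j)}-1\le2\theta Ke^{-\alpha R/2}\le\tfrac12e^{-\alpha R/2}\le e^{-\theta K(1+R)}\le e^{\theta(T_3-T_j)},
\end{equation*}
that is, $e^{\theta T_i}\le e^{\theta T_j}+e^{\theta T_3}$. Thus $2\theta\kappa$ is strongly hyperbolic.
\end{proof}

\end{document}
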